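\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\R{{\mathbb{R}}}
\def\C{{\mathbb{C}}}
\def\P{{\mathbb{P}}}
\def\OO{{\mathcal{O}}}
\def\LL{{\mathcal{L}}}
\def\MM{{\mathcal{M}}}
\def\HH{{\mathcal{H}}}
\def\II{{\mathcal{I}}}
\def\JJ{{\mathcal{J}}}
\def\EE{{\mathcal{E}}}
\def\FF{{\mathcal{F}}}
\def\GG{{\mathcal{G}}}
\def\KK{{\mathcal{K}}}
\def\PP{{\mathcal{P}}}
\def\tS{{\widetilde{S}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Big cotangent bundles at low Chern slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

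\begin{abstract}
Let $G$ be an infinite group which is not commensurable with the fundamental group of a curve or of an abelian surface. We prove that every minimal complex surface of general type $S$ with $\pi_1(S)\simeq G$ and $c_1^2(S)\neq c_2(S)$ has big cotangent bundle. No linear representation or finite quotient of $G$ is required.
\end{abstract}

\maketitle

%----------------------------------------------------------------
\section{Introduction}

The value $1$ of the Chern slope $c_1^2/c_2$ divides the geography of minimal surfaces of general type. Bogomolov \cite{Bo77} showed that above this value the cotangent bundle is \emph{big}, that is, $h^0(\Sym^m\Omega_S^1)$ grows like $m^3$. This is the source of his boundedness theorem for curves, and of McQuillan's theorem on entire curves \cite{McQ98}. (The statement on entire curves has just been announced for all surfaces of general type \cite{E26}.) Below $1$ the Riemann--Roch formula gives no sections, and often there are none, as for nonsingular surfaces in $\P^3$. Bigness is known there for special surfaces, for instance those with many $(-2)$-curves \cite{RR14}. See \cite{BOR26,LX26} for recent work.

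\vspace{0.3cm}

The fundamental group does not force the slope to be larger than $1$. Troncoso and Urz\'ua \cite{TU19} proved that, for any projective group $G$, the slopes of surfaces with group $G$ are dense in $[1,3]$, and Falla Luza \cite{FL26} enlarged the interval to $[1/2,3]$. One can then turn the question around: \textit{Does the fundamental group supply the positivity which the Chern numbers fail to supply?} Esnault asked whether an infinite fundamental group forces the existence of even one symmetric differential. Brunebarbe, Klingler and Totaro \cite{BKT13}, building on work of Katzarkov and Zuo, proved this when the group has a linear representation with infinite image. They obtained bigness when there is a generically immersive period map. These methods need a representation, and there are infinite projective groups with no nontrivial one \cite{HW26}. Our result has no such hypothesis.

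\begin{theorem}\label{main}
Let $S$ be a minimal nonsingular complex projective surface of general type. Assume that $\pi_1(S)$ is infinite, and is commensurable neither with the fundamental group of a compact Riemann surface nor with $\Z^4$. If $c_1^2(S)\neq c_2(S)$, then $\Omega_S^1$ is big. If $c_1^2(S)=c_2(S)$, then $\Omega^1_S$ is big or nef.
\end{theorem}

Thus, for all groups outside a short list, Bogomolov's theorem holds on both sides of the line $c_1^2=c_2$. In particular, by \cite{TU19,FL26}, for each such projective group the slopes of surfaces with that group and big cotangent bundle are dense in $[1/2,3]$. The list consists of the groups in Reid's conjecture on slopes below $1/2$ (see \cite[Introduction]{TU19}), together with $\Z^4$. The group $\Z^4$ must be excluded because of double covers of abelian surfaces. The nef alternative is needed because of ample divisors in abelian threefolds. We expect these divisors and their \'etale quotients to be its only instances, but we do not prove this.

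\vspace{0.3cm}

Here is an outline of the argument. Let $\Gamma=\pi_1(S)$ act diagonally on the square of the universal cover, and let $Z$ be the quotient. This noncompact fourfold contains a compact diagonal $\Delta\simeq S$ with conormal bundle $\Omega_S^1$. Suppose that $\Omega_S^1$ is not big. Then there is a nef class $A$ which bounds the vanishing of all twisted symmetric differentials. We test $A$ against certain \emph{critical} curves, which record how the other compact subvarieties of $Z$ meet $\Delta$. If $A$ is positive on a critical curve, then sections on $Z$ have very few Taylor expansions along $\Delta$. This produces large subsets of small doubling in $\Gamma$, and the theorem of Breuillard, Green and Tao \cite{BGT12} shows that $\Gamma$ is virtually nilpotent. If $A$ vanishes on all critical curves, then a vanishing theorem on $Z$ descends to the jet bundles of $S$, and Riemann--Roch shows that $\Omega_S^1$ is nef.

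The use of $L^2$ sections with prescribed vanishing on an infinite covering goes back to Napier and Ramachandran \cite{NR98}; see also Takayama \cite{Ta03}. When $S$ is replaced by a curve, the space $Z$ and its jets along $\Delta$ were studied by Adachi \cite{Ad21}. The last section closes with examples and two conjectures.

%----------------------------------------------------------------
\section{Null classes, norms, and positive products}\label{s2}

We work over $\C$. From now on $S$ is a minimal surface of general type, $K=K_S$ and $\Omega=\Omega^1_S$. Line bundles are often written additively. Let $\pi\colon\P(\Omega)\to S$ be the bundle of rank one quotients, with tautological class $\xi$. Then $\xi^3=c_1^2-c_2$, and $\Omega$ is big (or nef) exactly when $\xi$ is. We omit $\pi^*$ from the notation.

\begin{definition}
A nonzero nef class $A\in N^1(S)_\R$ is \emph{null} if $N\cdot A\geq 0$ for every line bundle $N$ such that $H^0(S,\Sym^j\Omega\otimes N)\neq0$ for some $j\geq0$.
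\end{definition}

By the Hodge index theorem, a null class satisfies $K\cdot A>0$.

\begin{lemma}\label{exist}
If $\Omega$ is not big, then there is a null class.
\end{lemma}

\begin{proof}
The line bundles $N$ in the definition form a semigroup which contains all effective divisors. If one of them were anti-ample, then a positive multiple of $\xi$ would be the sum of an effective divisor and the pull-back of an ample one, and $\xi$ would be big. So the convex cone which they span is disjoint from the open cone of anti-ample classes. A linear form separating the two cones is a null class.
\end{proof}

\begin{lemma}\label{norm}
Let $A$ be null, and let $f\colon W\to S$ be a generically finite morphism from a nonsingular projective surface. If $N$ is a line bundle with $H^0(W,f^*\Sym^j\Omega\otimes N)\neq 0$, then $N\cdot f^*A\geq0$.
\end{lemma}

\begin{proof}
Regard a nonzero section as a homogeneous polynomial on the generic fiber of $T_S$, with coefficients in $\C(W)$. Its norm to $\C(S)$ is a nonzero section of $\Sym^{j\deg f}\Omega\otimes\OO_S(f_*N)$. Hence $f_*N\cdot A\geq0$.
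\end{proof}

We recall the positive product on the threefold $\P(\Omega)$, following \cite{BFJ09}. To a big class $\zeta$ one attaches a curve class $\langle\zeta^2\rangle$, homogeneous of degree $2$ in $\zeta$. It is nonnegative on effective divisors, and $\langle\zeta^2\rangle\cdot\zeta=\vol(\zeta)$. The volume is $C^1$ on the big cone, with differential $3\langle\zeta^2\rangle$. If $\zeta$ is rational and $T$ is a prime divisor, then $\langle\zeta^2\rangle\cdot T$ is the restricted volume of $\zeta$ on $T$ \cite[Theorems A and B]{BFJ09}. For $\zeta$ pseudoeffective, $\langle\zeta^2\rangle$ is defined as the limit of $\langle(\zeta+\delta h)^2\rangle$ as $\delta\to0^+$, where $h$ is ample.

\begin{proposition}\label{product}
Assume that $\xi$ is pseudoeffective and not big, and let $A=\pi_*\langle\xi^2\rangle$. Let $M$ be an ample line bundle on $S$. Then:
\begin{enumerate}
\item The class $A$ is zero or null.
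\item $\lim_{\delta\to0^+}\vol(\xi+\delta M)/\delta=3A\cdot M$.
\item $A\cdot M\leq K\cdot M$, and the inequality is strict if $\xi$ is not nef.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $m$ such that $h=\xi+mM$ is ample. For small $\delta>0$, the class $\xi_\delta=\xi+\delta M$ equals $(1-\delta/m)\xi+(\delta/m)h$. So it is big, and $\langle\xi_\delta^2\rangle\to\langle\xi^2\rangle$. Hence $\langle\xi^2\rangle\cdot\xi=\lim\vol(\xi_\delta)=0$. Intersecting $\langle\xi^2\rangle$ with an effective divisor $j\xi+N$ gives (1). Integrating the differential of the volume gives (2).

For (3) we may replace $M$ by a large multiple. Let $Y\in|M|$ be general and let $T=\pi^{-1}(Y)$. By Miyaoka's generic semipositivity theorem \cite{Mi87}, the class $\eta=\xi|_T$ is nef. Also $\eta^2=K\cdot M>0$. For rational $\delta$, the restricted volume $\langle\xi_\delta^2\rangle\cdot T$ is at most $\vol(\eta+\delta M)$. In the limit we get $A\cdot M\leq\eta^2$.

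Suppose that $\xi\cdot\sigma<0$ for an irreducible curve $\sigma$. For small $\delta$, the asymptotic multiplicity of $\xi+\delta h$ along $\sigma$ is positive \cite[Prop.~2.8]{ELMNP06}, and it does not decrease as $\delta$ decreases. So there is a rational $c>0$ such that, for all small rational $\delta$, every section of $k\xi_\delta$ vanishes to order at least $ck$ along $\sigma$. As $\sigma$ is not a fiber of $\pi$, it meets $T$. Let $\mu$ be the blow-up of $T$ at a point of $\sigma$, with exceptional curve $E$. Bounding the restricted volume as before, we obtain
$$A\cdot M\leq\vol(\mu^*\eta-cE).$$
If the right side is not zero, the Zariski decomposition gives $\mu^*\eta=P+D$, where $P$ is nef, $D\geq cE$, and the right side is $P^2$. Now $\eta^2=P^2+P\cdot D+\mu^*\eta\cdot D$. If $P^2=\eta^2$, then $\mu^*\eta\cdot D=D^2=0$, and so $D\equiv0$ by the Hodge index theorem. This is absurd, hence $A\cdot M<\eta^2$.
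\end{proof}

%----------------------------------------------------------------
\section{The diagonal covering and small doubling}\label{s3}

Let $\tS$ be the universal cover of $S$, and let $\Gamma=\pi_1(S)$. The group is \emph{generically large} if only countably many irreducible curves in $S$ are images of compact curves in $\tS$. Otherwise, the Shafarevich map of Campana and Koll\'ar \cite{Ca94,Ko93} goes to a point or to a curve, and $\Gamma$ is finite or commensurable with the fundamental group of a compact Riemann surface. So \textit{we assume from now on that $\Gamma$ is generically large}. In particular it is infinite.

Let
$$Z=(\tS\times\tS)/\Gamma .$$
This is an infinite unramified covering of $S\times S$. Its projections $p,q\colon Z\to S$ have fibers isomorphic to $\tS$. The diagonal gives a compact surface $\Delta\subset Z$, which we identify with $S$. Its ideal $\II$ satisfies $\II^j/\II^{j+1}=\Sym^j\Omega$.

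All metrics on $\tS$ and $Z$ will be pulled back from $S$ and $S\times S$. The \emph{density} of a closed space $W$ of $L^2$ holomorphic sections of a hermitian line bundle is
$$b_W(z)=\sup\{|s(z)|^2 : s\in W,\ \|s\|\leq1\}=\sum_i|s_i(z)|^2,$$
where $\{s_i\}$ is an orthonormal basis. It is bounded above by the mean value inequality. If $W\neq0$, then $dd^c\log b_W$ plus the curvature form is a positive current. If $W'\subset W$ has finite codimension $n$, then $b_W-b_{W'}$ has integral $n$ and tends to $0$ at infinity.

Fix a hermitian line bundle $L$ on $S$ with positive curvature form $\omega$, and put $\LL=p^*L\otimes q^*L$. We replace $L$ by a large multiple. Then, by H\"ormander's $L^2$ estimates on complete K\"ahler manifolds \cite{De82}, the full spaces of $L^2$ holomorphic sections of $L$ and $2L$ on $\tS$, and of $\LL$ on $Z$, have densities bounded below by a positive constant.

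Let $\HH(t)$ be the space of $L^2$ holomorphic sections of $\LL$ which vanish to order at least $t$ along $\Delta$. Let $\beta_t$ be its density, and put
$$n(t)=\dim \HH(0)/\HH(t).$$
This number is finite since $\Delta$ is compact. We will relate its growth to the group by means of the following result, which combines \cite[Theorem 4.6]{Tao08} and \cite[Theorem 1.6]{BGT12}.

\begin{theorem}\label{bgt}
For each $\kappa$ there is an integer $k$ with the following property. Any finite nonempty subset $B$ of a group with $|BB^{-1}|\leq\kappa|B|$ is covered by $k$ left cosets of a virtually nilpotent subgroup.
\end{theorem}

\begin{proposition}\label{nilpotent}
If $n(t)=O(t^2)$, then $\Gamma$ is virtually nilpotent.
\end{proposition}

\begin{proof}
In this proof $c$ and $\kappa$ denote positive constants independent of $t$. Choose $x_0\in\tS$ lying on no compact curve. Let $V$ be the space of $L^2$ holomorphic sections of $2L$ on $\tS$. Let $V(t)$ be the subspace of those vanishing to order at least $t$ at $x_0$, and let $b_t$ be its density. Fix a small constant $0<\delta<\inf b_0$ and a relatively compact fundamental domain $F_0\subset\tS$. Put
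$$U_t=\{b_t<\delta\},\qquad B_t=\{\gamma\in\Gamma:\gamma F_0\cap U_t\neq\emptyset\}.$$
Since $V(t)$ has finite codimension, $U_t$ is relatively compact and $B_t$ is finite. Since $\bigcap_t V(t)=0$, the functions $b_t$ decrease to $0$. So the sets $B_t$ increase to $\Gamma$.

\medskip
\textit{Step 1: $|B_t|\geq ct^2$.} Let $u=\log(b_t/\sup b_0)$ and $m=\log(\sup b_0/\delta)$. Then $u\leq0$ and $dd^cu\geq-2\omega$, and $u\geq-m$ outside $U_t$. There is a smooth $\chi\colon\tS\to[0,1]$ which equals $1$ near $\overline{U_t}$, satisfies $|dd^c\chi|\leq\kappa$, and has compact support of volume at most $\kappa|B_t|$. (Add the translates by $B_t$ of a fixed bump function, and compose with a fixed truncation.) Define
$$w=u \ \text{ on the interior of }\{\chi=1\},\qquad w=\max(u,-2m\chi)\ \text{ on }\{u>-2m\}.$$
These open sets cover $\tS$, and the definitions agree on the overlap. Moreover $\kappa\omega+dd^cw\geq0$, and $w=0$ outside the support of $\chi$.

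The set $\{w=-\infty\}$ is compact and analytic, so $x_0$ is an isolated point of it. Outside a small ball around $x_0$, replace $w$ by its maximum with a very negative constant. The properties above are preserved, and now $w$ is locally bounded away from $x_0$. So the positive measure $(\kappa\omega+dd^cw)^2$ is defined. Its mass at $x_0$ is at least the square of the Lelong number of $w$ \cite[Chapter III]{De12}, hence at least $ct^2$. By Stokes' theorem,
$$ct^2\leq\int_{\operatorname{Supp}\chi}(\kappa\omega+dd^cw)^2=\int_{\operatorname{Supp}\chi}(\kappa\omega)^2,$$
and the claim follows.

\medskip
\textit{Step 2: $|B_t^{-1}B_t|\leq\kappa\, n(2t)$.} Let $x,y\in U_t$, and let $F\in\HH(2t)$ have norm $1$. Its lift to $\tS\times\tS$ is bounded by a constant. Choose sections $s_x,s_y$ of $L$ on $\tS$, of norm $1$, with $|s_x(x)|\geq c$ and $|s_y(y)|\geq c$. Then $F'=F\cdot(s_x\boxtimes s_y)$ is an element of the Hilbert tensor product $V\otimes V$ of norm at most $\kappa$.

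As $F'$ vanishes to order $2t$ at $(x_0,x_0)$, its image in $\OO/\mathfrak m_{x_0}^t\otimes\OO/\mathfrak m_{x_0}^t$ is zero. The space $V(t)^\perp$ injects into $\OO/\mathfrak m^t_{x_0}$. Therefore
$$F'\in \big(V(t)\otimes V\big)\oplus\big(V(t)^\perp\otimes V(t)\big),$$
and so
$$|F'(x,y)|^2\leq\|F'\|^2\big(b_t(x)b_0(y)+b_0(x)b_t(y)\big).$$
Thus $\beta_{2t}(x,y)\leq\kappa\delta$, with $\kappa$ independent of $\delta$. We choose $\delta$ so that this is less than $\frac12\inf\beta_0$.

The function $\beta_0-\beta_{2t}$ is a sum of squared norms of holomorphic sections. By the mean value inequality, its integral over the unit ball of $Z$ centered at the image of $(x,y)$ is at least $c$. For each $\gamma\in B_t^{-1}B_t$ there is such a center in the image of $F_0\times\gamma F_0$, and the corresponding balls have bounded overlap. Since $\int_Z(\beta_0-\beta_{2t})=n(2t)$, the claim follows.

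\medskip
The two steps and the hypothesis give $|B_t^{-1}B_t|\leq\kappa|B_t|$. By Theorem \ref{bgt}, the set $B_t^{-1}$ is covered by $k$ left cosets of a virtually nilpotent subgroup $\Gamma_t$, with $k$ independent of $t$. Fix a finite generating set of $\Gamma$, and take $t$ so large that $B_t^{-1}$ contains all words of length at most $k$. Then a ball of radius $k$ in the connected Schreier graph of $\Gamma/\Gamma_t$ has at most $k$ vertices. So it is the whole graph, and $\Gamma_t$ has finite index.
\end{proof}

%----------------------------------------------------------------
\section{Critical curves}\label{s4}

\begin{definition}
An irreducible curve $C\subset S$ is \emph{critical} if one of the following holds:
\begin{enumerate}
\item[(a)] It is the image of a compact curve in $\tS$.
\item[(b)] As a curve in $\Delta$, it lies on a compact irreducible surface $W\subset Z$ with $W\neq\Delta$ and $p(W)=S$.
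\end{enumerate}
\end{definition}

For example, the ramification curve of a double cover which induces an isomorphism of fundamental groups is of type (b). There may be infinitely many critical curves, and we do not assume that those of type (a) can be contracted.

A holomorphic section $F$ of $\LL$ on $Z$, not necessarily $L^2$, which vanishes to order at least $j$ along $\Delta$ has a \emph{symbol} $\sigma(F)\in H^0(S,\Sym^j\Omega\otimes 2L)$. Let $R_j$ be the space of these symbols. Then
\begin{equation}\label{count}
n(t)\leq\sum_{j<t}\dim R_j .
\end{equation}
Suppose that $\sigma(F)$ vanishes to order exactly $a$ along a curve $C$. Its \emph{leading term} along $C$ is the resulting nonzero section of $\Sym^j\Omega\otimes(2L-aC)$ on $C$. The next lemma says that this term is nearly a power of a fixed linear form.

\begin{lemma}\label{power}
Let $A$ be null, let $C$ be critical with $A\cdot C>0$, and let $e\geq0$. Then there are a nonsingular projective curve $C'$, a surjection $\nu\colon C'\to C$, a line subbundle $\lambda\subset\nu^*\Omega$ and an integer $c$ with the following property. If $j\geq c$ and $\sigma(F)\in R_j$ has order at most $e$ along $C$, then the pull-back to $C'$ of its leading term is divisible by $\lambda^{j-c}$.
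\end{lemma}

\begin{proof}
\textit{Type (a).} Let $E\subset\tS$ be a compact irreducible curve over $C$, and lift $F$ to $\tS\times\tS$. Let $\tau$ and $\tau'$ be local equations of $E\times\tS$ and $\tS\times E$. Then $F$ is nonzero modulo $\tau^{e+1}$, because its symbol is. Filter $\OO/(\tau^{e+1})$ first by powers of $\tau'$, and then by powers of $\tau$. The first nonzero term of $F$ is $\tau^a\tau'^bg$, where $a\leq e$ and $g$ is a nonzero section of $(L-aE)\boxtimes(L-bE)$ on $E\times E$.

Let $c_0$ be an upper bound for the degrees $(L-aE)\cdot E$ with $0\leq a\leq e$. For general $y\in E$, the section $g(\cdot,y)$ is nonzero, so it vanishes at $y$ to order at most $c_0$. On the other hand, $F$ vanishes to order at least $j$ at $(y,y)$. Hence $a+b+c_0\geq j$, and $F$ is divisible by $\tau'^{\,j-c_0-e}$ modulo $\tau^{e+1}$. Writing $\tau'=\tau+(\tau'-\tau)$, we see that it is divisible by $(\tau'-\tau)^{j-c_0-2e}$ modulo $\tau^{e+1}$. So the leading term of the symbol is divisible by $(d\tau)^{j-c_0-2e}$. We take for $C'$ the normalization of $C$, and for $\lambda$ the saturation of the conormal line.

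\medskip
\textit{Type (b).} Let $W'\to W$ be a resolution, and choose an irreducible curve $C'\subset W'$ over $C\subset\Delta$. We may assume that $C'$ is nonsingular. The map $q\colon W'\to S$ is dominant. Indeed, otherwise its fibers would give compact curves in $\tS$ whose images cover $S$.

Let $i$ be the order of $F(x,\cdot)$ at $y$, for a general point $(x,y)\in W$. The derivatives of $F$ in the second variable of order less than $i$ vanish on $W$. So those of order $i$ define a nonzero section of $q^*\Sym^i\Omega\otimes\LL$ on $W'$. It vanishes to order at least $j-i$ along $C'$, since $F$ vanishes to order $j$ along $\Delta$. By Lemma \ref{norm},
$$(j-i)\,C'\cdot q^*A\leq\LL\cdot q^*A .$$
As $C'\cdot q^*A>0$, we get $i\geq j-c_0$ for an integer $c_0$ independent of $F$ and $j$.

Take coordinates $(s,u)$ on $W'$ at a general point of $C'$, with $C'=\{s=0\}$. In a chart of $S$, the two projections are
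$$x=x(s,u),\qquad y=x+s^kv(s,u),$$
where $k\geq1$ and $v(0,u)\neq0$. The direction of $v(0,u)$ is given by the lift of $W'$ to the blow-up of $Z$ along $\Delta$. So it defines a line subbundle of $\nu^*T_S$. Let $\lambda$ be its annihilator. Expand $F(x,x+w)=\sum_{n\geq j}F_n(x;w)$, with $F_n$ homogeneous of degree $n$ in $w$, so that $F_j=\sigma(F)$. The function
$$G(s,u,w)=s^{-kj}F(x,x+s^kw)=\sum_{n\geq j}s^{k(n-j)}F_n(x;w)$$
vanishes in $w$ to order at least $j-c_0$ at $w=v(s,u)$. After a linear change of $w$, holomorphic in $(s,u)$, we have $v=(1,0)$.

Let $G_l$ be the coefficient of $s^l$ in $G$. It is a polynomial in $w$ whose monomials have degrees between $j$ and $j+l$, and it vanishes to order at least $j-c_0$ at $(1,0)$. For $b\leq j$, its coefficient of $w_2^b$ is thus $w_1^{j-b}$ times a polynomial of degree at most $l$ which vanishes to order at least $j-c_0-b$ at $w_1=1$. This polynomial is zero if $j-c_0-b>l$. Therefore $w_2^{j-c_0-l}$ divides $G_l$.

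Finally, let $m$ be the multiplicity of $C'$ in $p^*C$, and let $a\leq e$ be the order of $\sigma(F)$ along $C$. Up to a unit, the leading term of $\sigma(F)$ is the part of degree $j$ of $G_{ma}$. So we can take $c=c_0+me$.
\end{proof}

\begin{proposition}\label{flat}
Assume that $A\cdot C>0$ for some null class $A$ and some critical curve $C$. Then a finite \'etale cover of $S$ has fundamental group $\Z^4$ and surjective Albanese map.
\end{proposition}

\begin{proof}
If a nonzero symbol has order $a$ along $C$, then $(2L-aC)\cdot A\geq0$. So $a\leq e$ for a fixed $e$. Filter $R_j$ by the order along $C$. By Lemma \ref{power}, the piece of order $a$ embeds in
$$H^0\big(C',\lambda^{j-c}\otimes\nu^*(\Sym^c\Omega\otimes(2L-aC))\big).$$
The bundle has fixed rank, so this space has dimension $O(j)$. Hence
\begin{equation}\label{linear}
\dim R_j=O(j).
\end{equation}
By \eqref{count} and Proposition \ref{nilpotent}, the group $\Gamma$ is virtually nilpotent.

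The hypothesis passes to finite \'etale covers. Indeed, the pull-back of $A$ is null by Lemma \ref{norm}. A curve over $C$ is critical, because $\tS$ is unchanged and $Z$ is replaced by a finite \'etale cover. So we may assume that $\Gamma$ is torsion free and nilpotent. As $\Gamma$ is infinite, the irregularity $g=h^0(\Omega)$ is positive.

We claim that $g\leq2$ and that the Albanese map is surjective. If its image is a curve, then $\Gamma$ surjects onto the fundamental group of a curve of genus $g$, and so $g=1$. Suppose that the image is a surface. A holomorphic $1$-form $\alpha$ defines the holomorphic function $\int_x^y\alpha$ on $Z$, whose first order term along $\Delta$ is $\alpha$. Multiply products of $j$ such functions by a section of $\LL$ which is nonzero on $\Delta$. By \eqref{linear}, the products of $j$ holomorphic $1$-forms span a space of dimension $O(j)$. So the image of the map $\P(\Omega)\dashrightarrow\P^{g-1}$ is at most a curve. This image is irreducible, spans $\P^{g-1}$, and contains a line, namely the image of a general fiber of $\pi$. Thus $g=2$, which proves the claim.

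It follows that the cup product $\bigwedge^2H^1(S,\Q)\to H^2(S,\Q)$ is injective. Its kernel is dual to $([\Gamma,\Gamma]/[\Gamma,[\Gamma,\Gamma]])\otimes\Q$ (see \cite[Chapter 3]{ABCKT96}). As $\Gamma$ is finitely generated, torsion free and nilpotent, we conclude that $\Gamma\simeq\Z^{2g}$. If $g=1$, then the fibers of the Albanese map lift to compact curves in $\tS$, which is excluded. So $g=2$.
\end{proof}

%----------------------------------------------------------------
\section{Key vanishing and bigness theorem}\label{s5}

Let $\MM=K_Z\otimes\LL^2$ and $L_0=\MM|_\Delta=2K+4L$. For $t\geq1$ consider the jet bundle
$$\PP_t=p_*(\MM\otimes\OO_Z/\II^t).$$
It has a filtration with quotients $\Sym^j\Omega\otimes L_0$ for $0\leq j<t$. We fix a very ample line bundle $H$ on $S$. In the next two results, the point is that the twists do not depend on $t$.

\begin{lemma}\label{nadel}
For each $t$ there is a coherent ideal $\JJ\subset\II^t$ with the following properties. The sheaf $\FF=\MM\otimes\OO_Z/\JJ$ has compact support, and $\GG=p_*\FF$ satisfies
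$$H^i(S,\GG\otimes N)=0$$
for all $i>0$ and all nef line bundles $N$. In particular $\GG\otimes 2H$ is globally generated.
\end{lemma}

\begin{proof}
Let $\psi=\log\beta_{t+1}$, and let $\JJ$ be the multiplier ideal of germs $f$ with $|f|^2e^{-\psi}$ locally integrable. The function $\psi$ is bounded above, and it is bounded outside a compact set. So $\FF$ has compact support. Near $\Delta$ we have $e^\psi=O(\operatorname{dist}(\cdot,\Delta)^{2t+2})$. As $\Delta$ has codimension $2$, this gives $\JJ\subset\II^t$.

Let $\mathcal A^\bullet(\psi)$ be the complex of sheaves of $(0,\bullet)$-forms $u$ with values in $\MM\otimes p^*N$ such that $(|u|^2+|\bar\partial u|^2)e^{-\psi}$ is locally integrable. Let $A^\bullet(\psi)$ be the complex of global forms for which it is integrable on $Z$. As in the proof of Nadel's theorem, $\mathcal A^\bullet(\psi)\subset\mathcal A^\bullet(0)$ are fine resolutions of $\MM\otimes p^*N\otimes\JJ\subset\MM\otimes p^*N$. Their quotient $\mathcal Q^\bullet$ is a fine resolution of $\FF\otimes p^*N$ with compact support. Using a cut-off function and the boundedness of $\psi$ at infinity, we get an exact sequence
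$$0\to A^\bullet(\psi)\to A^\bullet(0)\to H^0(Z,\mathcal Q^\bullet)\to0 .$$
Now write $\MM\otimes p^*N=K_Z\otimes\LL\otimes(\LL\otimes p^*N)$. The metric of $\LL$ multiplied by $e^{-\psi}$ is semipositive, and $\LL\otimes p^*N$ comes from an ample line bundle on $S\times S$. So both $A^\bullet(\psi)$ and $A^\bullet(0)$ are exact in positive degrees, by the $L^2$ estimates on the complete K\"ahler manifold $Z$ \cite{De82}. (One may use the smooth weights $\log(\beta_{t+1}+\epsilon)$ and pass to a weak limit.) Hence $H^i(Z,\FF\otimes p^*N)=0$ for $i>0$.

The sheaves $R^ip_*\FF$ are coherent, since $\FF$ has compact support. Taking $N$ sufficiently ample shows that they vanish for $i>0$. This gives the vanishing for $\GG$. The last assertion follows by Castelnuovo--Mumford regularity.
\end{proof}

The support of $\FF$ may be much larger than $\Delta$. A null class allows us to discard the rest of it.

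\begin{proposition}\label{vanishing}
Let $A$ be a null class with $A\cdot C=0$ for every critical curve $C$. Let $\EE_t$ be the image of $\GG\to\PP_t$. Then:
\begin{enumerate}
\item The sheaf $\PP_t/\EE_t$ is supported on finitely many critical curves and points.
\item $H^i(S,\EE_t\otimes(K+3H+N))=0$ for all $i>0$ and all nef line bundles $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Sigma$ be the support of $\FF$. Call $x\in S=\Delta$ \emph{good} if it lies on no critical curve of type (a), and on no two-dimensional component $W\neq\Delta$ of $\Sigma$ with $p(W)=S$. On an irreducible curve which is not critical, all but countably many points are good.

Let $x$ be good. The fiber $\Sigma\cap p^{-1}(x)$ is a compact analytic subset of $\tS$, so $x\in\Delta$ is an isolated point of it. Hence $\Sigma$ is finite over $S$ near $x$, and $\Delta$ is the only component through $x$ which dominates $S$. Separating $x$ from the rest of the fiber, we get a decomposition of analytic stalks
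$$\GG_x=\FF_x\oplus\GG''_x .$$
The first summand surjects onto $(\PP_t)_x$, and the second maps to zero. This proves (1).

Let $\KK$ be the kernel of $\GG\to\PP_t$. At a good point,
$$\KK_x=(\MM\otimes\II^t/\JJ)_x\oplus\GG''_x .$$
By Lemma \ref{nadel}, to prove (2) it suffices to show that $H^2(\KK\otimes(K+3H+N))=0$. By Serre duality, we must show that any morphism $\varphi\colon\KK\to N'$ is zero, where $N'=-3H-N$.

The generic fiber of $\GG$ is the direct sum of the contribution of $\Delta$ and that of the other components of $\Sigma$. Let $\rho$ be the projection onto the second summand, which lies in the generic fiber of $\KK$. Near a good point, $\rho$ is induced by the projection onto $\GG''_x$. So the rational map $\varphi\rho\colon\GG\dashrightarrow N'$ is regular at good points. It therefore gives a morphism $\GG\to N'+D$, where $D$ is supported on critical curves. If it is nonzero, then $N'+D+2H$ is effective, because $\GG\otimes2H$ is globally generated. But $(N'+D+2H)\cdot A=-(H+N)\cdot A<0$. Hence $\varphi\rho=0$.

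Choose $r>t$ with $\II^r\subset\JJ$ at a general point of $\Delta$. As $\varphi$ kills torsion, its restriction to the first summand gives a rational map
$$p_*(\MM\otimes\II^t/\II^r)\dashrightarrow N',$$
which is again regular at good points. If $\varphi\neq0$, this map is nonzero. Passing to a graded piece, we obtain a nonzero morphism $\Sym^j\Omega\otimes L_0\to N'+D$, for some $j$ and some $D$ supported on critical curves. Since $\Sym^jT_S\simeq\Sym^j\Omega\otimes(-jK)$ and $A$ is null, this gives
$$(N'+D-L_0-jK)\cdot A\geq0 .$$
This is false, because $D\cdot A=0$, $N'\cdot A<0$, and $L_0$ and $K$ are nef. So $\varphi=0$.
\end{proof}

\begin{proposition}\label{nef}
Assume that $\Omega$ is not big, and that every null class has degree zero on every critical curve. Then $\Omega$ is nef, $c_1^2=c_2$, and $K$ is a null class.
\end{proposition}

\begin{proof}
By Lemma \ref{exist} there is a null class $A_0$, so Proposition \ref{vanishing} applies. The sheaf $\EE_t$ has rank $r=t(t+1)/2$, and
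$$c_1(\EE_t)=c_1(\PP_t)-D_t,\qquad c_1(\PP_t)=\frac{t^3}{6}K+O(t^2),$$
where $D_t$ is effective and supported on critical curves. As $\EE_t\otimes2H$ is globally generated, $c_1(\EE_t)+2rH$ is effective. Hence $D_t\cdot H=O(t^3)$. So, along a subsequence, $6c_1(\EE_t)/t^3$ converges to a class $\Lambda\in N^1(S)_\R$, and
\begin{equation}\label{lambda}
\Lambda\cdot A=K\cdot A>0\quad\text{for every null class }A.
\end{equation}

Put $N_0=K+3H$. Let $M$ be an ample line bundle, and let $s\geq0$ be an integer. By Riemann--Roch,
$$\chi(\EE_t\otimes(N_0+sM))-\chi(\EE_t\otimes N_0)=s\,c_1(\EE_t)\cdot M+\frac{rs}{2}M\cdot(sM+2N_0-K).$$
The last term is nonnegative. By Proposition \ref{vanishing}, both Euler characteristics are dimensions of spaces of sections. As $\EE_t\subset\PP_t$, we obtain
$$\sum_{j<t}h^0\big(\P(\Omega),j\xi+L_0+N_0+sM\big)\geq s\,c_1(\EE_t)\cdot M.$$
Fix $\epsilon>0$ and take $s=\lceil\epsilon t\rceil$. The summands divided by $t^3$ are uniformly bounded. For $j=\lfloor xt\rfloor$, their upper limit is at most $\vol(x\xi+\epsilon M)/6$, by continuity of the volume. Dividing by $t^4$ and applying Fatou's lemma, we get
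\begin{equation}\label{integral}
\int_0^1\vol(x\xi+\epsilon M)\,dx\geq\epsilon\,\Lambda\cdot M .
\end{equation}

Suppose that $\xi$ is not pseudoeffective. Then the integrand vanishes unless $x=O(\epsilon)$, so the integral is $O(\epsilon^4)$. Thus $\Lambda\cdot M\leq0$ for all ample $M$, and so $\Lambda\cdot A_0\leq0$. This contradicts \eqref{lambda}.

Hence $\xi$ is pseudoeffective. Let $A=\pi_*\langle\xi^2\rangle$. By Proposition \ref{product}(2) and homogeneity, $\vol(x\xi+\epsilon M)/\epsilon$ tends to $3x^2A\cdot M$ as $\epsilon\to0$. It is uniformly bounded, since the volume is locally Lipschitz and $\vol(x\xi)=0$. So \eqref{integral} gives $A\cdot M\geq\Lambda\cdot M$. By continuity this holds for all nef real classes $M$.

Taking $M=A_0$ shows that $A\neq0$, so $A$ is null by Proposition \ref{product}(1). Taking $M=A$ and using \eqref{lambda} gives $A^2\geq K\cdot A$. Proposition \ref{product}(3) gives $K^2\geq K\cdot A$, again by continuity. Therefore $K^2A^2\geq(K\cdot A)^2>0$. By the Hodge index theorem all these inequalities are equalities, and $A\equiv K$. Now Proposition \ref{product}(3) shows that $\xi$ is nef. As it is not big, $c_1^2-c_2=\xi^3=0$.
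\end{proof}

We can now prove the main result, in a slightly more precise form.

\begin{theorem}\label{precise}
Let $S$ be a minimal surface of general type with generically large fundamental group. Then at least one of the following holds:
\begin{enumerate}
\item The bundle $\Omega^1_S$ is big.
\item A finite \'etale cover of $S$ has fundamental group $\Z^4$ and surjective Albanese map.
\item The bundle $\Omega^1_S$ is nef, $c_1^2(S)=c_2(S)$, and $\tS$ contains no compact curve.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $\Omega$ is not big. If some null class is positive on some critical curve, then (2) holds by Proposition \ref{flat}. Otherwise Proposition \ref{nef} applies. Then $\Omega$ is nef, so $S$ has no rational curves and $K$ is ample. Since $K$ is null, it has degree zero on all critical curves. So there are none, and (3) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
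As recalled at the beginning of Section \ref{s3}, the fundamental group is generically large. Case (2) of Theorem \ref{precise} is excluded by hypothesis.
\end{proof}

Neither (2) nor (3) can be removed. Let $S$ be a double cover of an abelian surface branched along a nonsingular ample curve. Then $c_2=2K^2$, and the ramification curve $R$ belongs to $|K|$. The pull-back of a general holomorphic $1$-form has $c_2$ simple zeros, all on $R$. It defines a surface $T\subset\P(\Omega)$, isomorphic to the blow-up of $S$ at these points. The class $\xi|_T$ is that of the strict transform of $R$, an irreducible curve of self-intersection $-K^2$. The surfaces $T$ sweep out $\P(\Omega)$, so $\xi$ is not big. Next, let $S$ be a nonsingular ample divisor in an abelian threefold. Then $\pi_1(S)\simeq\Z^6$, the bundle $\Omega$ is globally generated, and $c_1^2=c_2$. So $\Omega$ is nef and not big.

The first conjecture below would remove the hypothesis on the Chern numbers from Theorem \ref{main}, at the cost of adding $\Z^6$ to the list of groups. The second is an analogue in any dimension.

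\begin{conjecture}
Let $S$ be a surface of general type with infinite fundamental group, nef cotangent bundle, and $c_1^2(S)=c_2(S)$. Then a finite \'etale cover of $S$ is an ample divisor in an abelian threefold.
\end{conjecture}

\begin{conjecture}
Let $X$ be a nonsingular projective variety whose fundamental group is generically large and has no infinite abelian normal subgroup. Then $\Omega^1_X$ is big.
\end{conjecture}

%----------------------------------------------------------------
\begin{thebibliography}{ELMNP06}

\bibitem[Ad21]{Ad21}
M. Adachi, \emph{Weighted Bergman spaces of domains with Levi-flat boundary: geodesic segments on compact Riemann surfaces}, Trans. Amer. Math. Soc. 374 (2021).

\bibitem[ABCKT96]{ABCKT96}
J. Amor\'os, M. Burger, K. Corlette, D. Kotschick, D. Toledo, \emph{Fundamental groups of compact K\"ahler manifolds}, Math. Surveys and Monographs 44, Amer. Math. Soc., 1996.

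\bibitem[Bo77]{Bo77}
F. Bogomolov, \emph{Families of curves on a surface of general type}, Dokl. Akad. Nauk SSSR 236 (1977), 1041--1044.

\bibitem[BFJ09]{BFJ09}
S. Boucksom, C. Favre, M. Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. 18 (2009), 279--308.

\bibitem[BGT12]{BGT12}
E. Breuillard, B. Green, T. Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012), 115--221.

\bibitem[BOR26]{BOR26}
D. Brotbek, B. de Oliveira, E. Rousseau, \emph{Surfaces of general type with extremal cotangent dimension}, arXiv:2609.18798.

\bibitem[BKT13]{BKT13}
Y. Brunebarbe, B. Klingler, B. Totaro, \emph{Symmetric differentials and the fundamental group}, Duke Math. J. 162 (2013), 2797--2813.

\bibitem[Ca94]{Ca94}
F. Campana, \emph{Remarques sur le rev\^etement universel des vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Soc. Math. France 122 (1994), 255--284.

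\bibitem[De82]{De82}
J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. (4) 15 (1982), 457--511.

\bibitem[De12]{De12}
J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem[ELMNP06]{ELMNP06}
L. Ein, R. Lazarsfeld, M. Musta\c t\u a, M. Nakamaye, M. Popa, \emph{Asymptotic invariants of base loci}, Ann. Inst. Fourier 56 (2006), 1701--1734.

\bibitem[E26]{E26}
\emph{Entire curves on surfaces of general type}, preprint, arXiv:2612.24584.

\bibitem[FL26]{FL26}
M. Falla Luza, \emph{The geography of Chern slopes with prescribed fundamental group}, arXiv:2608.25306.

\bibitem[HW26]{HW26}
W. Hu, P. Wu, \emph{Projective surfaces with infinite fundamental group and trivial profinite completion}, arXiv:2611.17847.

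\bibitem[Ko93]{Ko93}
J. Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. 113 (1993), 177--215.

\bibitem[LX26]{LX26}
X. L\"u, W.-Y. Xu, \emph{Orbifold Chern slopes of surfaces with negative second Segre number and big cotangent bundle}, arXiv:2611.26152.

\bibitem[McQ98]{McQ98}
M. McQuillan, \emph{Diophantine approximations and foliations}, Publ. Math. IH\'ES 87 (1998), 121--174.

\bibitem[Mi87]{Mi87}
Y. Miyaoka, \emph{Deformations of a morphism along a foliation and applications}, Proc. Sympos. Pure Math. 46, Part 1, Amer. Math. Soc., 1987, 245--268.

\bibitem[NR98]{NR98}
T. Napier, M. Ramachandran, \emph{The $L^2$ $\bar\partial$-method, weak Lefschetz theorems, and the topology of K\"ahler manifolds}, J. Amer. Math. Soc. 11 (1998), 375--396.

\bibitem[RR14]{RR14}
X. Roulleau, E. Rousseau, \emph{Canonical surfaces with big cotangent bundle}, Duke Math. J. 163 (2014), 1337--1351.

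\bibitem[Ta03]{Ta03}
S. Takayama, \emph{Seshadri constants and a criterion for bigness of pseudo-effective line bundles}, Math. Z. 243 (2003), 179--199.

\bibitem[Tao08]{Tao08}
T. Tao, \emph{Product set estimates for non-commutative groups}, Combinatorica 28 (2008), 547--594.

\bibitem[TU19]{TU19}
S. Troncoso, G. Urz\'ua, \emph{Savage surfaces}, arXiv preprint, December 2019.

\end{thebibliography}
\end{document}
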